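# The Penrose inequality and its rigidity for continuous metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Riemannian Penrose inequality for Huisken's isoperimetric mass on asymptotically flat 3-manifolds whose metric is only continuous. The horizon may have any number of components, the topology is arbitrary, and no decay rate is assumed. Equality forces the Schwarzschild exterior, or Euclidean space when there is no horizon. The main step is a density theorem: such a metric is a limit of smooth metrics of nonnegative scalar curvature whose ADM masses are asymptotically at most its isoperimetric mass. We also answer the quasi-local rigidity question of Antonelli, Fogagnolo, Nardulli and Pozzetta.

## 1. Results

Let $M$ be a smooth connected orientable 3-manifold with compact, possibly empty, boundary. Suppose the complement of a compact set is identified with $\{|x|>1\}\subset\mathbb R^3$, and write $M_R=M\setminus\{|x|>R\}$. A continuous metric $g$ is *$C^0$-asymptotically flat* if it tends to the Euclidean metric $g_E$ as $|x|\to\infty$. For smooth metrics, "AF" means asymptotically flat in the classical sense.

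Following [AFNP], we say that $\mathrm{Sc}_g\ge0$ *in the approximate sense* if there are smooth metrics $g_j\to g$, locally uniformly, with $\mathrm{Sc}_{g_j}\ge-\varepsilon_j$ and $\varepsilon_j\downarrow0$. The boundary is *trapped* if the $g_j$ can also be chosen with $H_{\partial M}\le\varepsilon_j$. Here $H=\operatorname{div}\nu$, and $\nu$ points into $M$. A smooth metric with $\mathrm{Sc}\geq0$ and minimal boundary satisfies both conditions.

For a bounded set $E$ with volume $|E|$ and perimeter $P(E)$, put
$$\Psi_0(P)=\frac{P^{3/2}}{6\sqrt\pi},\qquad D_g(E)=|E|-\Psi_0(P(E)).$$
Huisken's isoperimetric mass [Hu] is
$$m_{\rm iso}(g)=\limsup_{P(E)\to\infty}\frac{2D_g(E)}{P(E)}.$$
Bounded changes of volume and perimeter do not affect this limit, so it depends only on the end.

Attach a collar to $M$ along $\partial M$. An *enclosure* is a bounded set of finite perimeter containing the collar. Its perimeter counts any part of $\partial M$ that it leaves uncovered. The regions $M_R$ and $\Omega_k$ are understood to contain the collar when they are used to form enclosures. Let $A(g)$ be the infimum of the perimeters of enclosures. It is zero if $\partial M=\emptyset$ and positive otherwise. If $\partial M$ is outer minimizing, $A(g)$ is its total area.

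**Theorem 1 (Penrose inequality and rigidity).** *Let $g$ be continuous and $C^0$-asymptotically flat, with $\mathrm{Sc}_g\ge0$ in the approximate sense and with trapped or empty boundary. Then*
$$m_{\rm iso}(g)\ge\sqrt{A(g)/16\pi}.$$

- *If $\partial M=\emptyset$, equality holds if and only if $(M,g)$ is isometric to $\mathbb R^3$.*
- *If $\partial M\neq\emptyset$, equality holds if and only if some open set $W\subset M\setminus\partial M$ with compact complement is isometric to the Schwarzschild exterior $\big(\{|y|>\frac m2\},(1+\frac m{2|y|})^4g_E\big)$ with $m=\sqrt{A(g)/16\pi}$.*

An isometry here is a locally bi-Lipschitz homeomorphism that preserves the metric tensor almost everywhere. Smoothness in the given charts cannot be expected, since the hypotheses survive $C^1$ changes of coordinates.

**Theorem 2 (density).** *Let $g$ be continuous and $C^0$-asymptotically flat, with $\mathrm{Sc}_g\ge0$ in the approximate sense and $m_{\rm iso}(g)<\infty$. There are compact regions $\Omega_k$ exhausting $M$, and smooth AF metrics $h_k$ on $M$ that are harmonically flat at infinity and have $\mathrm{Sc}_{h_k}\ge0$, such that:*

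1. *$\sup_{\Omega_k}|h_k-g|_g\to0$;*
2. *$P_g(F\cap\Omega_k)\le(1+o(1))P_{h_k}(F)$, uniformly over enclosures $F$;*
3. *$\limsup_k m_{\rm ADM}(h_k)\le m_{\rm iso}(g)$.*

*If $\partial M$ is trapped, one can also arrange $H_{\partial M}\le0$ for every $h_k$.*

**Theorem 3 (local rigidity).** *Let $g$ be a continuous metric on a 3-manifold $O$ without boundary, with $\mathrm{Sc}_g\ge0$ in the approximate sense. If $D_g(E)\le0$ for every open $E\Subset O$, then $(O,g)$ is locally isometric to $\mathbb R^3$.*

### Previous results

For smooth AF metrics, the Penrose inequality is due to Huisken–Ilmanen [HI] for one horizon component and to Bray [B2] in general. In that setting $m_{\rm iso}=m_{\rm ADM}$; see [JL].

Huisken conjectured that a positive mass theorem for $m_{\rm iso}$ should hold for continuous metrics. Jauregui, Lee and Unger [JLU] showed that $m_{\rm iso}\ge0$ for every $C^0$-asymptotically flat metric, whatever its curvature. What remains of the conjecture in this class is therefore rigidity. The best results I know are these.

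- Benatti, Fogagnolo and Mazzieri [BFM] proved the isoperimetric Penrose inequality for smooth metrics with weak asymptotics and connected horizon. They also proved rigidity for smooth metrics.
- Antonelli, Fogagnolo, Nardulli and Pozzetta [AFNP] constructed sets with $D_g\ge0$ for continuous metrics. They proved Theorem 3 for smooth $g$ and posed the continuous case as an open question.
- Mazurowski and Yao [MY] proved a positive mass theorem with rigidity for continuous metrics on $\mathbb R^3$ with power decay, using a different mass. Burkhardt-Guim [BG] treated small perturbations of Euclidean space, using another mass.
- Graf and Hafemann [GH] proved density and positive mass theorems for $W^{1,p}_{-\tau}$ metrics. In dimension three they require $p>3$ and $\tau>1/2$.
- The recent preprint [X] (see also [FGP]) proves an isoperimetric Penrose inequality for continuous metrics by inverse mean curvature flow, and a positive mass theorem beyond asymptotic flatness. I have seen only excerpts of it. Since that flow controls one horizon component, I do not claim the inequality for connected horizons as new.

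### What is new

To my knowledge the following are new:

- the inequality for the total area of a disconnected horizon, even for smooth $C^0$-asymptotically flat metrics;
- both rigidity statements of Theorem 1 for continuous metrics;
- Theorem 2, which complements the lower semicontinuity theorem of [JL];
- Theorem 3, which answers the question of [AFNP].

### Method

Latorre and Segura de León [LS] solve $-\operatorname{div}(Du/|Du|)+|Du|=f$ for data too rough to give pointwise bounds. They carry a bounded field $z$ in place of $Du/|Du|$. They pass to the limit in the conservation law $-\operatorname{div}(e^{-u}z)=e^{-u}f$, which comes from [MS], and recover the nonlinear identities afterwards.

We use this idea with the roughness in the metric instead of the datum. It proves Theorem 3, and it supplies the mass lower bound with which we locate a large constant mean curvature sphere around the core of $M$. We cut along that sphere and attach a scalar-flat end of almost optimal mass.

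## 2. Tools

We use De Giorgi–Moser theory and the regularity of isoperimetric and area-minimizing boundaries freely. We also use four known results.

**(T1) Density estimates.** Let the metric be uniformly comparable to $g_E$ on $B_s(x)$. Suppose that $x$ lies in the support of $E$, and that
$$P(E)\le P(E\setminus B_t(x))+\kappa|E\cap B_t(x)|\qquad(t<s).$$
Then $V(t)=|E\cap B_t(x)|$ satisfies $V^{2/3}\le CV'+C\kappa V$. Hence $V(t)\ge ct^3$ for $t\le\min(s,c/\kappa)$. If the same holds for the complement of $E$, then $P(E;B_t(x))\ge ct^2$. The constants depend only on the comparison with $g_E$.

**(T2) Smoothing** ([Mi], [SY]). Let an AF metric be smooth with $\mathrm{Sc}\ge0$ on both sides of a closed interior surface. Suppose the induced metrics and mean curvatures agree along the surface. Then for each $\varepsilon>0$ there is a smooth metric with $\mathrm{Sc}\ge0$, harmonically flat at infinity, that is $(1+\varepsilon)$-bi-Lipschitz to the given one and has mass within $\varepsilon$ of it. Solving the conformal corrections with Neumann conditions preserves the sign of $H_{\partial M}$.

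**(T3) Bray's theorem** ([B2, Theorems 2, 3, 19 and §§6–7]; see also [BL]). Let $h$ be smooth and harmonically flat at infinity, with $\mathrm{Sc}_h\ge0$. Let $F$ be an enclosure bounded by an outer minimizing minimal surface. Then $m_{\rm ADM}(h)\ge\sqrt{P_h(F)/16\pi}$.

The proof gives metrics $h(t)=u_t^4h$ with $e^{-t}\le u_t\le1$, and sets $F(t)$ of least $h(t)$-perimeter among those containing $F$. The function $u_t$ is harmonic outside $F(t)$, and $\partial F(t)$ is minimal with area $P_h(F)$. The mass $m(t)$ is locally Lipschitz, and
$$m(t)\ge\sqrt{P_h(F)/16\pi},\qquad m'(t)=-2\big(m(t)-\operatorname{cap}(t)\big)\le0\quad\text{a.e.}$$
Here $4\pi\operatorname{cap}(t)$ is the flux of the $h(t)$-harmonic function $\phi$ with $\phi=0$ on $\partial F(t)$ and $\phi\to1$ at infinity.

Give two copies of the exterior of $F(t)$ the metrics $(\frac{1\pm\phi}2)^4h(t)$. Glue them along $\partial F(t)$ and add a point at the infinity of the minus copy. This *conformal double* has one end, has mass $m(t)-\operatorname{cap}(t)$, and can be smoothed as in (T2).

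**(T4) Small mass** (Dong–Song [DS, Proposition 3.5]). Let $N_k$ be complete smooth one-ended AF manifolds with $\mathrm{Sc}\ge0$ and masses tending to zero. There are bounded smooth domains $Z_k$ with $P(Z_k)\to0$, and embeddings $N_k\setminus Z_k\to\mathbb R^3$ whose differentials are uniformly $o(1)$-close to isometries. In particular, for bounded $E\subset N_k$,
$$|E\setminus Z_k|\le(1+o(1))\,\Psi_0\big(P(E)+o(1)\big).\tag{2.1}$$

**Improving the approximations.** On a fixed $M_{L+1}$, solve $-\Delta_{g_j}\chi_j=1$, with $\chi_j=0$ on the outer boundary and $\partial_\nu\chi_j=-1$ on $\partial M$. Then $0\le\chi_j\le C(L)$. For large $j$ the metric $(1+\varepsilon_j\chi_j)^4g_j$ has $\mathrm{Sc}\ge0$, and it has $H_{\partial M}\le0$ in the trapped case.

Interpolate with $g_E$ on $L\le|x|\le L+1$ and take a diagonal sequence. We may thus assume that
$$g_j\to g\text{ uniformly on }M,\qquad g_j=g_E\text{ near infinity},\qquad \mathrm{Sc}_{g_j}\ge0\text{ on }M_{L_j},\quad L_j\to\infty.\tag{2.2}$$
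The same conformal correction works on a coordinate ball.

## 3. The conservation law

**Lemma 4.** *Let $h$ be a smooth AF metric on $\mathbb R^3$ with $\Lambda^{-1}g_E\le h\le\Lambda g_E$. Let $E_0\subset B_{\Lambda r_0}(p)$ be a smooth outward minimizing domain. Suppose $\partial E_0$ is connected, with area $4\pi r_0^2$ and Hawking mass $\mu_0=\frac{r_0}2(1-\frac1{16\pi}\int H^2)$.*

*Then there are a proper locally Lipschitz function $\rho\ge r_0$, equal to $r_0$ on $E_0$, and a field $z$ with $|z|\le1$, such that:*

*(a) $z\cdot\nabla\rho=|\nabla\rho|$, and $\operatorname{div}(\rho^{-2}z)=0$ outside $\overline{E_0}$;*

*(b) $P(\{\rho<s\})=4\pi s^2$ for $s>r_0$;*

*(c) $\rho(x)\ge c(\Lambda)|x-p|$;*

*(d) if $\mathrm{Sc}_h\ge0$ on $\{\rho\le r\}\setminus E_0$, then for a.e. $s\in(r_0,r)$,*
$$\int_{\partial\{\rho<s\}}|\nabla\rho|^2\le4\pi s^2\Big(1-\frac{2\mu_0}s\Big).$$

*Proof.* Let $u$ be the proper weak inverse mean curvature flow from $E_0$ [HI, Theorem 3.1], extended by zero on $E_0$. Set $\rho=r_0e^{u/2}$. Part (b) is the exponential growth of area [HI, Lemma 1.6]. The level sets are connected [HI, Lemma 4.2], so their Hawking mass is nondecreasing while $\mathrm{Sc}\ge0$ [HI, §5]. Since $H=|\nabla u|=2|\nabla\rho|/\rho$, this gives (d).

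For (a) we argue as in [LS]. Outside $E_0$, the function $u$ is a locally uniform limit of solutions of
$$\operatorname{div}z_\epsilon=\sqrt{|\nabla u_\epsilon|^2+\epsilon^2},\qquad z_\epsilon=\frac{\nabla u_\epsilon}{\sqrt{|\nabla u_\epsilon|^2+\epsilon^2}}.$$
These satisfy $0\le\operatorname{div}(e^{-u_\epsilon}z_\epsilon)\le\epsilon e^{-u_\epsilon}$. A weak-$*$ limit $z$ therefore has $\operatorname{div}(e^{-u}z)=0$, that is, $\operatorname{div}z=z\cdot\nabla u$. Lower semicontinuity gives $\operatorname{div}z\ge|\nabla u|$, so $z\cdot\nabla u=|\nabla u|$. Put $z=0$ on $E_0$.

For (c), let $w=\rho^{-2}$. Test (a) with $\chi w^{q-1}$, where $\chi\ge0$ is a cutoff supported outside $\overline{E_0}$. This gives
$$\int\chi|\nabla w^q|\le5\int|\nabla\chi|\,w^q\qquad(q\ge5/4).$$
Let $d=|x-p|>2\Lambda r_0$. The $L^1$ Sobolev inequality and Moser iteration give
$$w(x)\le C\Big(d^{-3}\int_{B_{d/2}(x)}w^{5/4}\Big)^{4/5}.$$
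By (b) and the isoperimetric inequality, $|\{w>t\}|\le Ct^{-3/2}$. So the integral is at most $Cd^{1/2}$, and $w(x)\le Cd^{-2}$. For $d\le2\Lambda r_0$, use $\rho\ge r_0$. ∎

## 4. Proof of Theorem 3

Work in a chart centred at a given point. Correct the approximations as in §2 and interpolate with $g_E$ outside $B_1$. We obtain smooth metrics $g_j\to g$ uniformly on $\mathbb R^3$, Euclidean near infinity, with $\mathrm{Sc}_{g_j}\ge0$ on $B_1$. The limit $g$ is unchanged on $B_1$. Write $d$ for its distance, $d_p=d(p,\cdot)$, and $\mathcal B_s(p)$ for its metric balls.

**Step 1.** *There is $r_*>0$ such that for all $p\in B_{1/2}$ and $s\le r_*$,*
$$\Delta_gd_p^2=6\ \text{ weakly on }\mathcal B_{r_*}(p),\qquad|\mathcal B_s(p)|=\tfrac43\pi s^3.\tag{4.1}$$

Apply Lemma 4 to $g_j$, starting from a geodesic ball about $p$ so small that $r_0\to0$ and $\mu_0\to0$ as $j\to\infty$. Sufficiently small balls are outward minimizing: by (T1), their least-perimeter enclosures lie in a region foliated by mean-convex spheres.

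By (c) we can fix $r_*$, independent of $j$ and $p$, with $\{\rho_j\le r_*\}\subset B_{1/4}(p)$. Put $q_j=|\nabla\rho_j|$. For $s\le r_*$, the coarea formula with (b) and (d), and the hypothesis $D_g\le0$, give
$$\int_{\{\rho_j<s\}}q_j=\tfrac43\pi s^3+o(1),\qquad\int_{\{\rho_j<s\}}q_j^3\le\tfrac43\pi s^3+o(1),\qquad|\{\rho_j<s\}|\le\tfrac43\pi s^3+o(1).$$
Now $q^3-3q+2=(q-1)^2(q+2)$, and $|z_j-\nabla\rho_j|\le|q_j-1|$ by (a). Hence
$$\int_{\{\rho_j<r_*\}}\Big(|q_j-1|^2+|z_j-\nabla\rho_j|^2\Big)\to0.\tag{4.2}$$

A subsequence of $\min(\rho_j,r_*)$ converges almost everywhere and weakly in $W^{1,3}_{\rm loc}$ to a function $\rho$. By (4.2), $|\nabla\rho|_g\le1$ and $|\{\rho<s\}|=\frac43\pi s^3$ for $s\le r_*$. Together with (c), this shows that $\rho$ vanishes exactly at $p$. Since $g$ is continuous, it follows that $\rho\le d_p$.

Test (a) with $\chi\beta(\rho_j)\rho_j^2$, where $\chi$ is Lipschitz and $\beta\in C_c^\infty(0,r_*)$. By (4.2) we may pass to the limit:
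$$\int\beta(\rho)\nabla\rho\cdot\nabla\chi+\chi\Big(\beta'(\rho)+\frac{2\beta(\rho)}\rho\Big)=0.$$
Taking $\chi=\rho$ and using the volume identity gives $\int\beta(\rho)|\nabla\rho|^2=\int\beta(\rho)$. So $|\nabla\rho|=1$ a.e. on $\{\rho<r_*\}$. Taking $\beta(\rho)=\rho$ on the support of $\chi$ gives $\Delta\rho^2=6$ on $\{0<\rho<r_*\}$. This equation extends across $p$ because $\rho$ is Lipschitz.

It remains to show that $v=d_p-\rho\ge0$ vanishes on $\{\rho<r_*\}$. Note that $\nabla v\cdot\nabla\rho\le0$. For $\epsilon<r<r_*$, test $\Delta\rho^2=6$ with $v\,(\min(\rho^{-3},\epsilon^{-3})-r^{-3})_+$. The result is
$$r^{-3}\int_{\{\rho<r\}}v\le\epsilon^{-3}\int_{\{\rho<\epsilon\}}v.$$
The right side tends to zero with $\epsilon$, since $v(p)=0$. This proves (4.1).

**Step 2.** *Property (4.1) implies flatness.* Squared distances are used in a related global rigidity argument by Carron and Tewodrose [CT].

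By the theorems of Rademacher and Fubini, almost every $p\in B_{1/2}$ has the following property. For a.e. $y\in\mathcal B_{r_*}(p)$, the function $\frac12d(\cdot,y)^2$ is differentiable at $p$, with gradient of length $d(p,y)$. Fix such a $p$ and a $g(p)$-orthonormal basis $e_i$.

For small $t$, the functions $(d_p^2-d_{p+te_i}^2)/2t$ are uniformly bounded and harmonic on $\mathcal B_{r_*/2}(p)$. As $t\to0$ they converge locally uniformly to harmonic functions $\Phi^i$, and $|\Phi|=d_p$. Therefore
$$2|d\Phi|^2=\Delta|\Phi|^2=6.$$
So $\Phi$ is locally Lipschitz and $|\det d\Phi|\le1$, with equality only where $d\Phi$ is an isometry.

Any blow-up of $\Phi$ at $p$ is an entire Lipschitz harmonic map for the constant metric $g(p)$. It is linear and preserves norms. Hence $\Phi$ has local degree $\pm1$ at its only zero $p$. For $s<r_*/2$, it therefore maps $\mathcal B_s(p)$ onto the Euclidean ball of radius $s$. By the area formula,
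$$\tfrac43\pi s^3\le\int_{\mathcal B_s(p)}|\det d\Phi|\le|\mathcal B_s(p)|=\tfrac43\pi s^3.$$
So $d\Phi$ is an isometry a.e., and almost every value has exactly one preimage. In particular $\Phi$ preserves volume and does not increase lengths.

Let $y,y'\in\mathcal B_{s/4}(p)$ with $d(y,y')=2\ell$. The disjoint balls $\mathcal B_\ell(y)$ and $\mathcal B_\ell(y')$ have essentially disjoint images. By (4.1), these images have full measure in the Euclidean balls of radius $\ell$ about $\Phi(y)$ and $\Phi(y')$. Hence $|\Phi(y)-\Phi(y')|\ge2\ell$.

Thus $\Phi$ preserves distances on $\mathcal B_{s/4}(p)$. This ball contains the origin if $p$ is chosen close enough to it. ∎

## 5. An extension of almost optimal mass

Write $\langle\cdot\rangle$ for the average over a surface and $K$ for its Gauss curvature.

**Proposition 5.** *There are $\delta_0,C>0$ with the following property. Let $0<\delta\le\delta_0$, and let $\gamma$ be a smooth metric of area $4\pi$ on $S^2$ such that*
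$$\langle|\nabla\varphi|^2+K\varphi^2\rangle\ge(1-\delta)\langle\varphi^2\rangle+\big\langle(\varphi-\langle\varphi\rangle)^2\big\rangle\quad\text{for all }\varphi.\tag{5.1}$$
*Then for each $\theta\in[\frac12,1]$ there is a scalar-flat AF metric $N^2ds^2+s^2\gamma_s$ on $[1,\infty)\times S^2$ with $\gamma_1=\gamma$ and boundary mean curvature $2\theta$. All the $\gamma_s$ have the same area form, and*
$$2m_{\rm ADM}\le1-\theta^2+C\delta,\qquad\int_1^\infty\langle N\rangle\,\frac{ds}{s^2}\le C.\tag{5.2}$$

The construction combines the path of metrics of Mantoulidis–Schoen [MaS] with the lapse equation of Bartnik [Ba] and Shi–Tam [ST]; compare [LiS]. We need an error that is linear in $\delta$ and requires no pointwise control of $K$.

*Proof.* **Step 1: $\gamma$ is almost round.** Write $\gamma=e^{2f}\gamma_*$, with $\gamma_*$ the unit round metric. By Hersch's balancing lemma we may assume $\langle x_ie^{2f}\rangle=0$ for $i=1,2,3$. In this step all operators and averages refer to $\gamma_*$. We claim that
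$$\langle f^2e^{2|f|}\rangle\le C\delta.\tag{5.3}$$

Let $\lambda\in[1-\delta,1]$ be the first eigenvalue of $-\Delta_\gamma+K$. Let $e^\psi$ be its eigenfunction, with $\langle\psi\rangle=0$. The eigenvalue equation reads
$$1-\Delta(f+\psi)=\lambda e^{2f}+|\nabla\psi|^2.\tag{5.4}$$
Integrating it gives $\langle|\nabla\psi|^2\rangle=1-\lambda\le\delta$.

First consider any sequence of such metrics with $\delta\to0$. Along a subsequence, $e^{2f}dA_*/4\pi$ converges to a probability measure $\varpi$ with barycentre zero. By (5.4), $K\,dA_\gamma/4\pi=(1-\Delta f)\,dA_*/4\pi$ converges to $\varpi$ as a distribution. So (5.1) gives $\langle|\nabla\varphi|^2\rangle\ge\operatorname{Var}_\varpi(\varphi)$ for smooth $\varphi$. Logarithmic cutoffs then show that any atom of $\varpi$ has mass one, which the barycentre condition excludes.

The right side of (5.4) therefore has uniformly small mass on small discs. By the Brezis–Merle inequality [BM, Theorem 1], $\exp|f+\psi-\langle f\rangle|$ is bounded in every $L^p$. So is $e^{|\psi|}$, by the Moser–Trudinger inequality. The identity $\langle e^{2f}\rangle=1$ now bounds $\langle f\rangle$, and (5.4) bounds $f$ in $W^{1,3/2}$.

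Any subsequential limit solves $1-\Delta f=e^{2f}$ and is balanced, so it is zero. We conclude that, for $\delta_0$ small, $\|e^{2|f|}\|_2\le C$ and $\|f\|_4$ is as small as we wish.

Put $Z=e^{2f}-1-2f$. Then $0\le Z\le2f^2e^{2|f|}$, so $\|Z\|_1\le C\|f\|_4^2$. Equation (5.4) and the balancing condition become
$$(\Delta+2)(f+\psi)=-Z+(1-\lambda)e^{2f}-|\nabla\psi|^2+2\psi,\qquad2\langle x_if\rangle=-\langle x_iZ\rangle.$$
Modulo its kernel, which is spanned by the $x_i$, the operator $\Delta+2$ has an inverse bounded from $L^1$ to $L^4$. Thus $\|f\|_4\le C\sqrt\delta+C\|f\|_4^2$. Absorbing the last term gives $\|f\|_4\le C\sqrt\delta$, and (5.3) follows.

**Step 2: a path to the round metric.** For $\tau\in[0,1]$ let
$$\hat\gamma_\tau=e^{2\tau f}\gamma_*/c_\tau,\qquad c_\tau=\langle e^{2\tau f}\rangle_{\gamma_*}.$$
Since $2\langle f\rangle_{\gamma_*}=-\langle Z\rangle_{\gamma_*}$, we have $c_\tau\ge1-C\delta$. The form $\int(|\nabla\varphi|^2+K_\tau\varphi^2)\,dA_\tau$ is affine in $\tau$. It is therefore at least
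$$\lambda\int(\tau e^{2f}+1-\tau)\varphi^2\,dA_*\ge\lambda c_\tau\int\varphi^2\,dA_\tau.$$
So the first eigenvalue of $-\Delta+K$ is at least $1-C\delta\geq\frac12$ along the path.

We have $\partial_\tau\hat\gamma_\tau=b\hat\gamma_\tau$, where $b=2f-c_\tau'/c_\tau$. In the metric $\hat\gamma_\tau$, the function $b$ has mean zero, and $\int b^2\le C\delta$ by (5.3). Solve $\Delta_\tau\zeta=-b$, and pull back $\hat\gamma_\tau$ by the flow of $\nabla\zeta$ that is the identity at $\tau=1$. The new path has derivative $2T$, where $T$ is the trace-free Hessian of $\zeta$. Its area form is therefore constant.

Bochner's formula and the positivity of $-\Delta+K$ give
$$\int|T|^2=\tfrac12\int b^2-\int K_\tau|\nabla\zeta|^2\le\tfrac12\int b^2+\int\big|\nabla|\nabla\zeta|\big|^2.$$
Also
$$\big|\nabla|\nabla\zeta|\big|^2\le\big(|T|/\sqrt2+|b|/2\big)^2\le\tfrac34|T|^2+\tfrac34b^2.$$
Hence $\int|T|^2\le5\int b^2\le C\delta$.

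Reparametrize by a fixed smooth function to get $\gamma_s$, with $\gamma_1=\gamma$ and with $\gamma_s$ a fixed round metric for $s\ge2$. Let $\sigma=s^2|\partial_s\gamma_s|^2/8$, and let $\lambda(s)$ be the first eigenvalue of $-\Delta+K$ for $\gamma_s$. Then
$$1-\lambda(s)+\langle\sigma\rangle\le C\delta\,\mathbf 1_{[1,2]}(s).\tag{5.5}$$

**Step 3: the lapse.** The leaves of $N^2ds^2+s^2\gamma_s$ have mean curvature $2/(sN)$. Put $w=N^{-2}$. By the Gauss equation and the variation formula for $H$, the metric is scalar-flat exactly when
$$s\,\partial_sw=K-\frac{\Delta N}N-(1+\sigma)w.\tag{5.6}$$
Equivalently, $2s\,\partial_sN=N^2(\Delta N-KN)+(1+\sigma)N$. We solve this with $N=1/\theta$ at $s=1$.

On $[1,2]$, a small constant is a strict subsolution. Since $\lambda(s)>0$, a large multiple of the normalized positive first eigenfunction is a strict supersolution. So the equation stays uniformly parabolic, and a smooth solution exists on $[1,2]$. By [ST, Theorem 2.1] it continues for all $s\ge2$ and gives an AF metric, with $N=1+m_{\rm ADM}/s+O(s^{-2})$.

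Averaging (5.6) gives $(s\langle w\rangle)'\le1$, so $\langle w\rangle\le1$. Let $y=\exp\langle\log w\rangle\le1$. Dividing (5.6) by $w$ before averaging gives
$$\frac{sy'}y=\langle|\nabla N|^2+KN^2\rangle-1-\langle\sigma\rangle\ge\lambda(s)\langle N^2\rangle-1-\langle\sigma\rangle.\tag{5.7}$$
By Jensen's inequality, $\langle N^2\rangle\ge1/y$. Therefore
$$\big(s(1-y)\big)'\le1-\lambda(s)+\langle\sigma\rangle.$$
Since $y(1)=\theta^2$ and $s(1-y)\to2m_{\rm ADM}$, the mass bound follows from (5.5).

Finally, multiply (5.7) by $s^{-2}$ and integrate. Because $y\le1$, integration by parts gives $\int_1^Ss^{-1}(\log y)'\,ds\le-\log\theta^2$ for every $S$. So $\int_1^\infty s^{-2}\langle N^2\rangle\,ds\le C$, which implies the second bound in (5.2). ∎

## 6. Finding the sphere

Assume the hypotheses of Theorem 2 and (2.2). Put $m=m_{\rm iso}(g)$, which is nonnegative by [JLU]. Sets that nearly realize $m$ need not surround the core of $M$. To force this, we add mass at the core by a conformal change. We remove it again in §7.

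Fix a smooth measure $\omega\ge0$ of total mass $4\pi$, supported in the interior of $M_2$. Solve $-\Delta_{g_j}G_j\,dV_{g_j}=\omega$, with Neumann condition on $\partial M$ and $G_j\to0$ at infinity. The bounds for uniformly elliptic operators [LSW] give, uniformly in $j$,
$$0<G_j\le C,\qquad C^{-1}\le|x|G_j\le C\ \text{ on the end}.$$
By De Giorgi's estimate, a subsequence converges uniformly to the solution $G$ for $g$. Every blow-down limit of $RG(R\,\cdot)$ is Euclidean-harmonic off the origin, is bounded by $C/|x|$, and has the same flux as $1/|x|$. Hence $|x|G\to1$.

For $a>0$ set
$$g^a=(1+\tfrac a2G)^4g,\qquad g_j^a=(1+\tfrac a2G_j)^4g_j,\qquad m_a=m_{\rm iso}(g^a).$$
Since $G_j$ is superharmonic, $g_j^a$ has $\mathrm{Sc}\ge0$ on $M_{L_j}$.

For the rest of this section, replace $M_2$ by a ball, and extend the metrics and the functions $G_j,G$ over it using a fixed cutoff. We then work on $\mathbb R^3$. The masses are unchanged, and the curvature condition will be used only on $\{|x|>2\}$.

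**Lemma 6.** *There is $c>0$ such that $m_a\ge ca$ for all large $a$.*

*Proof.* On $\{|x|\ge2\}$, the metric $g_j^a$ is comparable to the Schwarzschild metric $(1+a/2|x|)^4g_E$, uniformly in $a$ and $j$. Let $E_0$ have least $g_j^a$-perimeter among bounded sets containing $B_2$. Comparison with Schwarzschild gives $ca^2\le P(E_0)\le Ca^2$.

If $x\in\partial E_0$ and $|x|\ge4$, then (T1) on $B_{|x|/2}(x)$ gives $P(E_0)\ge c|x|^2(1+a/|x|)^4$. Hence $a/C\le|x|\le Ca$. For large $a$, the sphere $\{|x|=4\}$ thus lies entirely inside or entirely outside $E_0$. If it lay outside, we would have $P(E_0)\ge ca^4$, which is impossible. By minimality, $B_4\subset E_0$.

So $\partial E_0$ is a smooth minimal surface. Minimality also makes $E_0$ and its complement connected, so $\partial E_0$ is connected. Its Hawking mass is $\mu_0=r_0/2\ge ca$.

Apply Lemma 4, with $\Lambda$ depending on $a$ but not on $j$. For fixed $r$ and large $j$, part (c) places $\{\rho\le r\}$ inside $B_{L_j}$. As in [Sh], part (d) and Hölder's inequality give
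$$\int_{\partial\{\rho<s\}}|\nabla\rho|^{-1}\ge4\pi s^2(1-2\mu_0/s)^{-1/2}\ge4\pi(s^2+\mu_0s).$$
By the coarea formula, $D_{g_j^a}(\{\rho<r\})\ge2\pi\mu_0r^2-Ca^3$. Let $j\to\infty$ and then $r\to\infty$. ∎

Fix $a$ so large that $m_a>m$. Constants may now depend on $a$.

**Lemma 7.** *Suppose that $P_{g^a}(E_i)=4\pi r_i^2\to\infty$ and $\liminf D_{g^a}(E_i)/(2\pi r_i^2)\ge m'>m$. Then a subsequence of $r_i^{-1}E_i$ converges in $L^1$ to a ball $B_1(\xi)$, where*
$$m'\le m+a(1-|\xi|^2).$$
*In particular $|\xi|<1$ and $m_a\le m+a$.*

*Proof.* The sets $E_i\setminus B_{\sqrt{r_i}}$ are asymptotically optimal in the Euclidean isoperimetric inequality. By its stability [FMP], $|r_i^{-1}E_i\,\triangle\,B_1(\xi_i)|\to0$ for suitable $\xi_i$. Also $P_g(E_i)=(1+o(1))4\pi r_i^2$. Pass to a subsequence with $|\xi_i|\to t\in[0,\infty]$, and with $\xi_i\to\xi$ if $t<\infty$.

Since $\int_{E_i}G^2\le Cr_i$, we have
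$$|E_i|_{g^a}=|E_i|_g+3a\int_{E_i}G+O(r_i),\qquad P_{g^a}(E_i)\ge P_g(E_i)+2a\int_{\partial^*E_i}G.$$
By convexity of $\Psi_0$,
$$D_{g^a}(E_i)\le D_g(E_i)+3a\int_{E_i}G-(1-o(1))\,ar_i\int_{\partial^*E_i}G+O(r_i).$$

Now use $|x|G\to1$ and Newton's formulas for the potentials of a ball and a sphere. The quantity $r_i^{-2}\int_{E_i}G$ tends to $2\pi(1-t^2/3)$ if $t\le1$, and to $4\pi/(3t)$ if $t\ge1$. Lower semicontinuity of weighted perimeter gives
$$\liminf r_i^{-1}\int_{\partial^*E_i}G\ge4\pi\min(1,1/t).$$
Together these yield $m'\le m+a(1-t^2)_+$. Since $m'>m$, we have $t<1$. ∎

**Proposition 8.** *There are $j(k)\to\infty$, $r_k\to\infty$ and $c_0>0$, and smooth domains $E_k$ with $B_{4c_0r_k}\subset E_k\subset B_{3r_k}\subset B_{L_{j(k)}}$, such that the following holds in the metric $g^a_{j(k)}$.*

*The boundary $\Sigma_k=\partial E_k$ is a sphere of area $4\pi r_k^2$. It has constant mean curvature $2/(r_k+\mu_k)$, where $\mu_k\to m_a$. Its induced metric, divided by $r_k^2$, satisfies (5.1) with $\delta_k=o(1/r_k)$.*

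*Proof.* We touch the isoperimetric profile with a model profile whose mass increases very slowly. Comparison of such profiles goes back to [B1].

**The functional.** Let $\eta=1/k<m_a$. Choose a set $F$ with
$$P_{g^a}(F)=4\pi s_1^2,\qquad D_{g^a}(F)>2\pi s_1^2(m_a-\eta/2),\qquad\pi\eta s_1^2>k.$$
Choose a smooth nondecreasing function $\mu$ with $r\mu'(r)\le\eta$, equal to $m_a-\eta$ on $[0,s_1]$ and to $m_a+\eta$ near infinity. Define
$$\Psi(4\pi r^2)=\tfrac43\pi r^3+4\pi\int_0^rs\mu(s)\,ds,\qquad J(E)=|E|_{g^a}-\Psi(P_{g^a}(E)).$$
Then $J(F)>k$. By the definition of $m_a$, there is $s_2>s_1$ such that $J(E)\le0$ whenever $P_{g^a}(E)\ge4\pi s_2^2$. Since $\mu>0$, we also have
$$\Psi(p+q)-\Psi(p)\ge\frac{q\sqrt{p+q}}{6\sqrt\pi}\ge\Psi_0(q).\tag{6.1}$$

Let $J_j$ be the same functional for $g_j^a$. Consider it on sets of finite volume whose $g_j^a$-perimeter is at most $16\pi s_2^2$. On this class $J_j-J\to0$ uniformly. Choose $j=j(k)\ge k$ so large that $L_j>6s_2$ and that all near-maximizers of $J_j$ have $J>k$.

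**A maximizer exists.** A maximizing sequence has a subsequence converging in $L^1_{\rm loc}$ to a set $E$. Cut its terms along spheres of slowly diverging radii, with cut areas tending to zero, so that the inner pieces converge to $E$ in $L^1$. An outer piece of perimeter $q$ has volume at most $\Psi_0(q)+o(1)$. By (6.1), discarding it lowers $J_j$ by at most $o(1)$. So $E=E_k$ is a maximizer.

Since $J(E)>k$, the perimeter constraint is inactive. Write $P(E)=4\pi r^2$, with $r=r_k\le2s_2$. Then $r_k\to\infty$, and
$$2D_{g^a}(E_k)/P_{g^a}(E_k)\ge m_a-\eta.$$

**Position and connectedness.** By maximality and (6.1), $E$ is outward minimizing, and
$$P(E)\le P(E')+\tfrac3r|E\setminus E'|\qquad\text{for }E'\subset E.\tag{6.2}$$
So (T1) applies to $E$ and its complement at all scales up to $cr$. In particular $E$ is bounded. It is isoperimetric, so its boundary is smooth.

By Lemma 7, along a subsequence $r_k^{-1}E_k\to B_1(\xi)$ in $L^1$, with $|\xi|<1$. The density estimates improve this to Hausdorff convergence of the boundaries. This gives the stated inclusions.

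By (6.2), a component of $E$ with perimeter $q$ has volume at least $qr/3$. The isoperimetric inequality first gives $q\ge cr^2$. Its asymptotically sharp form for large sets then gives $q\ge(1-o(1))4\pi r^2$. So $E$ is connected. Its complement is connected because $E$ is outward minimizing. Hence $\Sigma_k$ is connected.

**Variations.** Write $\mu=\mu(r)$ and $\theta=r/(r+\mu)$. The first variation of $J_j$ gives $H=1/\Psi'=2/(r+\mu)$. The second variation gives, for every $\varphi$,
$$\int_{\Sigma_k}|\nabla\varphi|^2-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)\varphi^2\ \ge\ -\Psi''H^3\Big(\int_{\Sigma_k}\varphi\Big)^2,\qquad\Psi''=\frac{1+\mu'}{16\pi r}.$$
The Gauss equation and $\mathrm{Sc}\ge0$ give $|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\ge\frac34H^2-K$. After rescaling to area $4\pi$, we obtain
$$\langle|\nabla\varphi|^2+K\varphi^2\rangle\ge3\theta^2\langle\varphi^2\rangle-2(1+\mu')\theta^3\langle\varphi\rangle^2.$$

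For large $k$ we have $2(1+\mu')\theta^3\ge1$. Since $3\theta^2-2\theta^3=1-(1-\theta)^2(1+2\theta)$, we also have
$$3\theta^2-2(1+\mu')\theta^3\ge1-\frac{3\mu^2}{r^2}-\frac{2\eta}r.$$
This proves (5.1) with $\delta_k=o(1/r_k)$. Taking $\varphi=1$ shows that $\Sigma_k$ is a sphere. Finally, $\mu_k=\mu(r_k)$ is within $\eta$ of $m_a$. ∎

## 7. Proof of Theorem 2

Return to $M$, and let $\Omega_k$ be the compact region bounded by $\Sigma_k$. We drop the index $k$. Put $U=1+\frac a2G_j$.

Give $\Omega$ the metric $U^4g_j$. Attach the extension from Proposition 5, with $\theta=r/(r+\mu)$ and with lengths scaled by $r$. Call the resulting metric $\hat g$. By Alexander's theorem, the glued manifold is diffeomorphic to $M$ by a map fixing $\Omega$. The induced metrics and mean curvatures agree along $\Sigma$, and
$$m_{\rm ADM}(\hat g)\le\tfrac r2(1-\theta^2+C\delta)\le m_a+o(1)\le m+a+o(1).\tag{7.1}$$

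**Removing the added mass.** Solve
$$\Delta_{\hat g}u\,dV_{\hat g}=\tfrac a2\,Uu\,\omega,\qquad\partial_\nu u=0\text{ on }\partial M,\qquad u\to1\text{ at infinity}.\tag{7.2}$$
The potential is nonnegative and compactly supported, so there is a solution with $0<u<1$. It is smooth up to $\Sigma$ from each side, with matching normal derivatives. On $\Omega$, the function $v=Uu$ is $g_j$-harmonic and satisfies the Neumann condition. We claim that
$$v=1+O(1/r)\text{ on }\Omega,\qquad u=1+O(1/r)\text{ outside }M_{c_0r}.\tag{7.3}$$

On $\Sigma$ we have $v\le U\le1+C/r$. By the maximum principle, $v\le1+C/r$ on $\Omega$.

Let $\kappa$ be the minimum of $1-u$ on the annulus $Y=\{c_0r\le|x|\le2c_0r\}$, and let $\varphi=\min(1-u,\kappa)$. Testing (7.2) with $\varphi$ gives $\|\nabla\varphi\|_2^2\le C\kappa$. Integrate along the lines of the extension and use the Cauchy–Schwarz inequality and (5.2):
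$$\int_\Sigma\varphi\le r^2\iint|\partial_s\varphi|\,dA_\gamma\,ds\le r^{3/2}\|\nabla\varphi\|_2\Big(\iint\frac N{s^2}\,dA_\gamma\,ds\Big)^{1/2}\le Cr^{3/2}\|\nabla\varphi\|_2.$$
The $BV$ Sobolev inequality on $(M,g_j^a)$ has a uniform constant. Applied to $\varphi\mathbf 1_\Omega$, it gives
$$c\kappa r^2\le\int_\Omega|\nabla\varphi|+\int_\Sigma\varphi\le Cr^{3/2}\sqrt\kappa.$$
So $\kappa\le C/r$, and $v\ge u\ge1-C/r$ at some point of $Y$.

Harnack's inequality for the nonnegative harmonic function $1+C/r-v$ now gives $v=1+O(1/r)$ on all of $Y$. The maximum principle, applied to $v$ inside and to $u$ outside, proves (7.3).

**Conclusion.** The metric $u^4\hat g$ equals $v^4g_j$ on $\Omega$ and is scalar-flat outside. It has $\mathrm{Sc}\ge0$ on both sides of $\Sigma$, with matching mean curvatures. The sign of $H_{\partial M}$ is the same as for $g_j$. By (7.3), the flux of $u$ at infinity is $\frac a2\int v\,\omega=2\pi a+o(1)$. Hence, by (7.1),
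$$m_{\rm ADM}(u^4\hat g)=m_{\rm ADM}(\hat g)-a+o(1)\le m+o(1).$$
Let $h_k$ be its smoothing by (T2), with $\varepsilon=1/k$. Assertions 1 and 3 and the boundary condition follow.

On the extension, let $\nu$ be the unit normal of the leaves. Since the $\gamma_s$ have the same area form, the field $s^{-2}\nu$ is divergence-free for $\hat g$. It has length at most one, and it is the unit normal on $\Sigma$. So the area created on $\Sigma$ when $F$ is replaced by $F\cap\Omega$ is at most the $\hat g$-perimeter discarded outside. With (7.3), this gives assertion 2. ∎

## 8. Proof of Theorem 1

We may assume that $m=m_{\rm iso}(g)$ is finite. Let $h_k$ be given by Theorem 2. The model spaces give equality, because $m_{\rm iso}$ depends only on the end and equals the ADM mass for them. It remains to prove the inequality and the "only if" statements.

### Empty boundary

Here $m\ge0$ by [JLU]. Suppose $m=0$. By the smooth positive mass theorem and Theorem 2(3), $m_{\rm ADM}(h_k)\to0$. Take $Z_k$ from (T4). Theorem 2(2) and the isoperimetric inequality of $(M,g)$ give $|Z_k\cap\Omega_k|_g\to0$. Passing to the limit in (2.1) gives $D_g(E)\le0$ for every bounded $E$.

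By Theorem 3, $(M,g)$ is a complete flat manifold. It has cubic volume growth, so it is $\mathbb R^3$.

### The inequality

Let $\partial M\ne\emptyset$, and let $F_k$ be the largest enclosure of least $h_k$-perimeter. Since $H_{\partial M}\le0$, the boundary of $M$ is a barrier, and $\partial F_k$ is a smooth outer minimizing minimal surface. By Theorem 2(2),
$$P_{h_k}(F_k)=A(h_k)\ge(1-o(1))A(g).\tag{8.1}$$
Now (T3) and Theorem 2(3) give $m\ge\sqrt{A(g)/16\pi}$.

### Equality

Suppose $m=\sqrt{A(g)/16\pi}>0$. We combine Bray's flow with (T4), in the spirit of Dong's stability theorem [D].

Run the flow (T3) from $(h_k,F_k)$. The total drop in mass tends to zero with $k$. So there are times $t_k\to0$ at which both the mass and the capacity tend to $m$. Let $F_k'=F_k(t_k)$, and let $W_k$ be its exterior. Let $\phi_k$ be the harmonic function from (T3), extended by zero on $F_k'$. The metrics $h_k(t_k)$ still satisfy assertions 1 and 2 of Theorem 2. Their conformal doubles $N_k$ have masses tending to zero.

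**Step 1: the limiting exterior.** For $x\in F_k'$ in any fixed compact subset of $M$, and $k$ large,
$$|F_k'\cap B_s(x)|\ge cs^3.\tag{8.2}$$
This holds for small $s$, and for $s\le|x|/2$ when $x$ is far out. The constant $c$ does not depend on the compact set.

Indeed, if $B_{s/2}(x)$ misses the obstacle $F_k$, apply (T1) to $F_k'$. Otherwise choose $x'\in F_k\cap B_{s/2}(x)$. If $B_{s/4}(x')$ misses the collar, apply (T1) to $F_k$. If it meets the collar, the collar itself supplies the volume.

By Theorem 2(2) and the isoperimetric inequality, $|F_k'\cap\Omega_k|\le C$. So (8.2) gives a fixed $R_0$ such that $F_k'$ misses $\{R_0\le|x|\le R_0+1\}$ for large $k$. Any part of $F_k$ or $F_k'$ beyond this annulus could be discarded, contrary to minimality. Hence $F_k'\subset M_{R_0}$.

By (8.2) and De Giorgi's interior and boundary estimates, the $\phi_k$ are locally equicontinuous on $M$. A subsequence converges locally uniformly to a function $\phi$ with $0\le\phi\le1$ and $\phi=0$ on $\partial M$. This function is $g$-harmonic on $W=\{\phi>0\}$. It is also harmonic on $\{|x|>R_0\}$, with flux $4\pi m>0$.

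By the maximum principle, $W$ contains $\{|x|>R_0\}$ and has no bounded component. So $W$ is connected, and $\phi$ is nonconstant with $0<\phi<1$ on $W$.

**Step 2: both metrics $g_\pm=(\frac{1\pm\phi}2)^4g$ are flat on $W$.** On compact subsets of $W$ they are uniform limits of the metrics on the two sheets of $N_k$. So locally they have $\mathrm{Sc}\ge0$ in the approximate sense.

Smooth $N_k$, with errors tending to zero, and apply (T4). Let $Z_k^\pm\subset W_k$ be the parts of $Z_k$ in the two sheets. The metric on the plus sheet is uniformly comparable to $h_k$. So is the metric on the minus sheet over each fixed $M_R$, because $\phi<1$. Since $P(Z_k)\to0$ and $W$ is connected, along a subsequence each indicator $\mathbf 1_{Z_k^\pm}$ tends to the constant $0$ or $1$ in $L^1_{\rm loc}(W)$.

Suppose one of the limits is $1$. Choose $R_k\in(R_0,R_0+1)$ so that the corresponding set covers all but area $o(1)$ of the sphere $\{|x|=R_k\}$.

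- In the plus case, $M_{R_k}\cup Z_k^+$ is an enclosure of perimeter $o(1)$.
- In the minus case, consider the enclosure $F_k'\cup Z_k^+\cup(M_{R_k}\setminus Z_k^-)$. Each point of $\partial F_k'\setminus\partial Z_k$ has a neighbourhood in $N_k$ that lies either inside $Z_k$ or outside it. Such a point is therefore interior to this enclosure. So the enclosure again has perimeter $o(1)$.

Both cases contradict (8.1), so both limits are $0$. Now (2.1) gives $D_{g_\pm}(E)\le0$ for all $E\Subset W$, and Theorem 3 applies.

**Step 3: identification.** Let $\psi=(1-\phi)/(1+\phi)$. Then
$$g_-=\psi^4g_+,\qquad g=(1+\psi)^4g_+.$$
Since $1\pm\phi$ are $g$-harmonic, $\psi$ is weakly $g_+$-harmonic. It is thus real analytic in Euclidean coordinates $y$ for $g_+$.

The smooth metric $\psi^4g_E$ is locally isometric to $\mathbb R^3$ as a metric space. It is flat by the Myers–Steenrod theorem. Vanishing of its trace-free Ricci tensor means that $\nabla^2(\psi^{-2})$ is a multiple of $g_E$, so $\psi^{-2}=\alpha|y|^2+\beta\cdot y+\beta_0$ locally. Since $\psi$ is harmonic and nonconstant, it follows that locally $\psi=b/|y-y_0|$. The constant $b>0$ is the same throughout the connected set $W$.

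The function $\varsigma=b/\psi$ satisfies $|\nabla\varsigma|=1$ and $\nabla^2\varsigma^2=2g_+$ in the metric $g_+$. It tends to $b$ at $\partial W$. By Harnack's inequality $\phi$ has a limit at infinity, and by the maximum principle $\phi$ stays strictly below that limit. So $\varsigma$ is a proper submersion of $W$ onto an interval $(b,\varsigma_\infty)$.

Its gradient flow gives $g_+=d\varsigma^2+\varsigma^2\gamma$ on $(b,\varsigma_\infty)\times S$. Here $(S,\gamma)$ is closed, connected, orientable and of curvature one, so it is the round sphere. Since $W$ has infinite volume, $\varsigma_\infty=\infty$. Therefore
$$g=(1+b/\varsigma)^4\,(d\varsigma^2+\varsigma^2\gamma)\qquad\text{on }\{\varsigma>b\}.$$
This is the Schwarzschild exterior of mass $2b$. The flux of $\phi=(\varsigma-b)/(\varsigma+b)$ is $8\pi b$, so $2b=m$. ∎
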